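\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{summarytheorem}{Theorem}
\newtheorem*{summarycorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sh}{sh}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\setminus}{\smallsetminus}

\title{Hyperbolic quotients of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated Coxeter group that is not virtually Abelian surjects onto a non-elementary word hyperbolic group. If the Coxeter group is irreducible, we can arrange that every proper parabolic subgroup has finite image, that a given finite set injects, and that the quotient has no nontrivial finite normal subgroup.

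The main step is a Dehn filling theorem for right-angled Coxeter groups: killing suitable finite index subgroups of all the wide parabolic subgroups at once gives a hyperbolic group. The fillings respect the symmetries of the defining graph, and their Cayley graphs are locally modelled on the hyperbolic coned-off space of Cashen, Chu, and Tao.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine which finitely generated Coxeter groups map onto non-elementary word hyperbolic groups. Spherical and affine Coxeter groups are virtually Abelian, so they do not. Every other irreducible Coxeter group $W$ has strong hyperbolic features. It virtually surjects onto a non-Abelian free group \cite{MV00}, and it contains rank-one elements \cite{CF10}. Cashen, Chu, and Tao \cite{CCT} recently showed that coning off the wide parabolic subcomplexes of the Davis complex gives a hyperbolic space on which $W$ acts acylindrically.

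None of this produces a hyperbolic quotient of $W$ itself. When all the Coxeter labels are finite, $W$ has property FA, so it has no infinite virtually free quotient. Small cancellation over the acylindrical action preserves elliptic subgroups, and with them the copies of $\mathbb{Z}^2$.

Duszenko \cite{Dus12} constructed non-elementary hyperbolic quotients of the \emph{minimal} non-affine Coxeter groups, which are reflection groups of hyperbolic simplices. Januszkiewicz \cite{Jan09} announced hyperbolicity results for quotients of large type Coxeter groups in which some special subgroups are made finite. Relatively hyperbolic Coxeter groups can be treated by Dehn filling \cite{Osi07,GM08}. To our knowledge, the general question has remained open: does every Coxeter group that is not virtually Abelian have a non-elementary hyperbolic quotient? We answer it affirmatively.

\begin{summarytheorem}[Theorem~\ref{thm:main}]
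Let $(W,S)$ be an irreducible finite rank Coxeter system that is neither spherical nor affine, and let $B\subset W$ be finite. There is an epimorphism from $W$ to a non-elementary hyperbolic group $G$ such that:
\begin{enumerate}
\item Every proper parabolic subgroup of $W$ has finite image.
\item The set $B$ injects.
\item $G$ has no nontrivial finite normal subgroup.
\end{enumerate}
\end{summarytheorem}

\begin{summarycorollary}[Corollary~\ref{cor:main}]
A finite rank Coxeter group has a non-elementary hyperbolic quotient if and only if it is not virtually Abelian. In that case it has such a quotient with property (T), and so does the corresponding Artin group.
\end{summarycorollary}

Our starting point is the idea of \cite{CCT} that collapsing the wide parabolic subcomplexes is enough to make a Coxeter group hyperbolic. We carry out the collapse algebraically, by making their stabilizers finite. For right-angled groups this gives a Dehn filling theorem that requires no relative hyperbolicity.

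\begin{summarytheorem}[Corollary~\ref{cor:filling}]
Let $C$ be the right-angled Coxeter group of a finite graph $\Gamma$, and let $H_1,\dots,H_r$ be stable subgroups. Every finite index subgroup of $C$ contains an $\Aut(\Gamma)$--invariant, finite index, normal subgroup $N$ of $C$ such that $C/\ncl{N\cap C_U\mid U\text{ wide}}$ is hyperbolic and each $H_i$ embeds in it as a quasiconvex subgroup.
\end{summarytheorem}

Invariance under $\Aut(\Gamma)$ is what allows us to pass to a general Coxeter group $W$. Following Haglund and Wise \cite{HW10}, we map $W$ to a group of the form $C\rtimes\Aut(\Gamma)$. The fine chains of \cite{CCT} show that $W$ survives in a filling, and a theorem of Ol'shanskii \cite{Ols93} turns the resulting homomorphism into a surjection. Because of this last step, we do not claim that the quotient of a general $W$ is obtained by filling alone.

\subsection{Why can the cone-off be made algebraic?}

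We want the Cayley graph of the filling to look locally like the coned-off space, so that it is hyperbolic by the Cartan--Hadamard theorem. The difficulty is that balls in the coned-off space are infinite, whereas residual finiteness only protects finite sets. A finite quotient may satisfy unexpected relations with few syllables, each a long element of a parabolic subgroup, and passing to a deeper quotient may create new ones. The following result removes this difficulty.

\begin{summarytheorem}[Theorem~\ref{thm:lifting}]
For every $m$, a right-angled Coxeter group $C$ has arbitrarily deep, $\Aut(\Gamma)$--invariant finite quotients with the following property. Any $m$ elements of the quotient can be lifted to $C$ so that, whenever two of them differ by an element of the image of a special subgroup, their lifts differ by an element of that special subgroup.
\end{summarytheorem}

The proof is an induction on rank. It uses two features of right-angled groups:
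\begin{itemize}
\item Special subgroups are retracts. This lets us fix their finite quotients one rank at a time.
\item The kernel of the retraction that kills one generator is a free product of groups of order two. This lets us arrange a given tuple along a tree.
\end{itemize}

\subsection{Connections to other results in the literature}

Behrstock, Hagen, Martin, and Sisto \cite{BHMS} construct hyperbolic quotients of mapping class groups by filling one level of the hierarchy at a time. In general they must assume that the hyperbolic groups arising along the way are residually finite, and a hyperbolic group that is not residually finite has since been announced \cite{OAI}. We need no such assumption, because we construct the finite quotients directly.

For free products of groups of order two, the lifting theorem is essentially Otto's construction of finite groups without short coset cycles \cite{Ott12,Ott18}. Our ``strings'' are his amalgamation chains, and the use of chordality and the Helly property also comes from that work. What is new here is the treatment of commuting generators, and the application to fillings. Retractions were used to build simplices of finite groups with large links by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS06}. Shepherd \cite{She} proved that products of convex cocompact subgroups of special groups are separable. That controls finitely many given elements, while we must control all short relations of the finite quotient.

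In the right-angled case, hyperbolicity of the coned-off space goes back to Abbott, Behrstock, and Durham \cite{ABD21}. The hierarchy of coned-off spaces for general Coxeter groups is developed in \cite{CCTb}.

\subsection{Plan of the paper}

Section~\ref{sec:prelim} states the results we quote. Section~\ref{sec:lifting} proves the lifting theorem, and Section~\ref{sec:filling} deduces the filling theorem. Both concern right-angled groups. Section~\ref{sec:quotients} treats arbitrary Coxeter groups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Coxeter groups and walls}

See \cite{Dav08} for background. Let $(W,S)$ be a finite rank Coxeter system with Davis complex $\Sigma$. We identify $\Sigma^{(1)}$ with the Cayley graph of $(W,S)$. For $T\subset S$, the special subgroup $W_T$ spans a subcomplex $\Sigma_T$. The conjugates of the $W_T$ are the \emph{parabolic subgroups}.

A \emph{wall} $M$ is the fixed set of a reflection $r_M$. The two components of its complement are \emph{halfspaces}. If $\fh$ is one of them, we write $\partial\fh:=M$, and $\fh^*=r_M\fh$ is the other. Distinct walls are \emph{transverse} if they meet. An edge path is a geodesic of $\Sigma^{(1)}$ exactly when it crosses no wall twice. A \emph{chain} is a sequence of disjoint walls bounding nested halfspaces. If $M$ and $M'$ are disjoint and $t:=r_{M'}r_M$, then $(t^jM)_{j\in\mathbb{Z}}$ is a chain.

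Disjoint walls \emph{osculate} if no wall separates them. Since only finitely many walls separate two given walls, a strict inclusion of halfspaces can be refined to a sequence of inclusions in which consecutive walls osculate. There are finitely many $W$--orbits of transverse pairs of walls, by cocompactness. The same holds for osculating pairs, because osculating walls are at uniformly bounded distance \cite{Cap06}; see also \cite[Section~2.2.2]{CCT}.

For $\alpha,\beta\subset S$, each double coset $W_\alpha wW_\beta$ has a unique shortest element $d$. Every element of the double coset can be written $adb$ with $a\in W_\alpha$, $b\in W_\beta$, and lengths adding. Moreover \cite[Lemmas~4.3.1 and~5.3.6]{Dav08}:
\begin{equation}\label{eq:kilmoyer}
W_\alpha\cap dW_\beta d^{-1}=W_{\alpha\cap d\beta d^{-1}}
\end{equation}

If $(W,S)$ is irreducible and nonspherical, then $W$ has trivial center and no nontrivial finite normal subgroup. A finite conjugacy class of involutions generates a finite normal subgroup, so in this case every wall has infinite orbit.

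\begin{theorem}[{Caprace--R\'emy \cite[Theorem~14]{CR09}}]\label{thm:CR}
Let $(W,S)$ be irreducible and neither spherical nor affine. If two disjoint halfspaces are bounded by distinct walls, then some halfspace is disjoint from both.
\end{theorem}

\subsection{Coned-off graphs}

A subset $T\subset S$ is \emph{wide} if $W_T$ has two nonspherical irreducible factors or has an irreducible affine factor of rank at least $3$. Call a family $\cF$ of subsets of $S$ \emph{admissible} if it contains all singletons and all wide subsets. Let $X_\cF$ be the Cayley graph of $W$ with respect to $\bigcup_{T\in\cF}W_T\setminus\{1\}$. For the smallest admissible family $\cF_0$, the metric on the vertices of $X_{\cF_0}$ is that of the coned-off space of \cite{CCT}.

\begin{theorem}[Cashen--Chu--Tao \cite{CCT}]\label{thm:CCT}\mbox{}
\begin{enumerate}
\item $X_{\cF_0}$ is hyperbolic. Stable subgroups of $W$ are finitely generated and quasiisometrically embedded in $X_{\cF_0}$.\label{CCT:hyp}
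\item Every geodesic segment of $\Sigma^{(1)}$ has a subsequence of vertices, including its endpoints, that is a uniform quasigeodesic in $X_{\cF_0}$.\label{CCT:greedy}
\item If $(W,S)$ is irreducible and neither spherical nor affine, then there are $\ell\in\mathbb{N}$ and disjoint walls $M_1$, $M_2$ such that every chain transverse to both has fewer than $2\ell$ walls.\label{CCT:fine}
\end{enumerate}
\end{theorem}

Item~\eqref{CCT:hyp} is Proposition~4.16, Theorem~4.19, and Corollary~4.20 of \cite{CCT}, and Item~\eqref{CCT:greedy} is Corollary~4.26. Item~\eqref{CCT:fine} says that there is a \emph{fine chain} with two walls. This holds because the fine chain metric is unbounded, by Theorem~4.19 and Proposition~5.28 of \cite{CCT}.

\begin{lemma}\label{lem:XF}
$X_\cF$ is hyperbolic for every admissible $\cF$.
\end{lemma}
\begin{proof}
By \cite[Corollary~2.4]{KR14}, adding edges to a hyperbolic graph gives a hyperbolic graph, provided the old geodesics between the endpoints of a new edge have uniformly bounded diameter in the new graph. The endpoints of an edge of $X_\cF$ lie in a coset $wW_T$ with $T\in\cF$. This coset is convex in $\Sigma^{(1)}$, so by Theorem~\ref{thm:CCT}~\eqref{CCT:greedy} it contains a uniform $X_{\cF_0}$--quasigeodesic joining them. Thus, every $X_{\cF_0}$--geodesic joining them stays uniformly close to $wW_T$, which has diameter at most $1$ in $X_\cF$.
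\end{proof}

\subsection{Hyperbolic toolbox}

We measure hyperbolicity by the four-point condition.

\begin{theorem}[{Cartan--Hadamard, \cite[Theorem~A.1]{Cou14}}]\label{thm:CH}
Let $\sigma>10^7\delta$. Let $X$ be a length space whose balls of radius $\sigma$ are $\delta$--hyperbolic and whose fundamental group is normally generated by loops of diameter less than $10^{-5}\sigma$. Then $X$ is $300\delta$--hyperbolic.
\end{theorem}

A non-elementary subgroup $H$ of a hyperbolic group $G$ normalizes a unique maximal finite subgroup $E_G(H)$ \cite[Proposition~1]{Ols93}.

\begin{theorem}[{Ol'shanskii \cite[Theorems~1 and~2]{Ols93}, Minasyan \cite[Theorem~1]{Min05}}]\label{thm:Ols}
Let $H_1,\dots,H_k$ be non-elementary subgroups of a hyperbolic group $G$, with all $E_G(H_i)$ trivial, and let $B\subset G$ be finite. There is an epimorphism from $G$ to a non-elementary hyperbolic group without nontrivial finite normal subgroups that is surjective on each $H_i$ and injective on $B$.
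\end{theorem}

\section{Lifting from finite quotients}\label{sec:lifting}

Let $\Gamma$ be a finite simplicial graph with vertex set $V$. Let $C$ be the right-angled Coxeter group generated by $V$, in which adjacent vertices commute. For $U\subset V$, let $C_U$ be the special subgroup, and let $\rho_U\colon C\to C_U$ be the retraction killing $V\setminus U$.

\begin{definition}
Let $\pi\colon C_U\to Q$ be an epimorphism. An \emph{exact lift} of $x_1,\dots,x_m\in Q$ is a choice of $\tilde x_i\in\pi^{-1}(x_i)$ such that for all $i$, $j$, and $\alpha\subset U$:
\[x_i^{-1}x_j\in\pi(C_\alpha)\implies\tilde x_i^{-1}\tilde x_j\in C_\alpha\]
We say $\pi$ \emph{lifts $m$--tuples} if every $m$--tuple has an exact lift.
\end{definition}

\begin{theorem}[Lifting]\label{thm:lifting}
For every $m$ and every finite index subgroup $N^0\leq C$, there is a torsion-free, $\Aut(\Gamma)$--invariant, finite index, normal subgroup $N$ of $C$, contained in $N^0$, such that $C\to C/N$ lifts $m$--tuples.
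\end{theorem}

The proof occupies the rest of this section. After shrinking $N^0$, assume it is torsion-free, normal, and $\Aut(\Gamma)$--invariant. Define constants:
\[m_{|V|}:=\max\{m,4\}\qquad m_{k-1}:=3m_k^4\qquad n:=m_0^2\]
By induction on $|U|$ we construct finite index normal subgroups $N_U$ of $C_U$, with quotients $Q_U:=C_U/N_U$, satisfying three conditions:
\begin{enumerate}[label=(I\arabic*)]
\item $N_U\leq N^0$, and for all $\alpha\subset U$ we have $N_\alpha\leq N_U$ and $\rho_\alpha(N_U)\leq N_\alpha$.\label{I1}
\item For every $s\in U$, the group $\ker\kappa$ acts trivially on all strings of length at most $n$.\label{I2}
\item $C_U\to Q_U$ lifts $m_{|U|}$--tuples.\label{I3}
\end{enumerate}
The terms in \ref{I2} are defined in Sections~\ref{sec:shadows} and~\ref{sec:strings}. The case $U=\emptyset$ is trivial. From now on, $U$ is nonempty and $N_\alpha$ has been constructed for all $\alpha\subsetneq U$.

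\subsection{Shadows}\label{sec:shadows}

Call a finite index normal subgroup $R$ of $C_U$ \emph{compatible} if $N_\alpha\leq R$ and $\rho_\alpha(R)\leq N_\alpha$ for all $\alpha\subsetneq U$. For example, by \ref{I1} for proper subsets and the identity $\rho_\beta\rho_\alpha=\rho_{\alpha\cap\beta}$, the following subgroup is compatible:
\[R_U:=C_U\cap N^0\cap\bigcap_{\alpha\subsetneq U}\rho_\alpha^{-1}(N_\alpha)\]
Let $R$ be compatible, and let $Q:=C_U/R$. For $\alpha\subsetneq U$, the image of $C_\alpha$ in $Q$ is a copy of $Q_\alpha$, and $\rho_\alpha$ descends to a retraction onto it. It follows that $Q_\alpha\cap Q_\beta=Q_{\alpha\cap\beta}$.

Fix $s\in U$. Let $U':=U\setminus\{s\}$, let $L\subset U'$ be the set of neighbors of $s$ in $U$, and let $\Omega:=Q_{U'}/Q_L$. For $A\subset\Omega$, let $F(A)$ be the free product of groups of order two, with generating set $A$. There is an epimorphism
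\[\theta\colon C_U\to F(\Omega)\rtimes Q_{U'}\]
that sends $s$ to the generator $Q_L\in\Omega$ and restricts to the quotient map on $C_{U'}$. Define $\kappa\colon F(\Omega)\to Q$ by $qQ_L\mapsto qsq^{-1}$. Put $K_A:=\kappa(F(A))$ and $K:=K_\Omega$. Then $Q=K\rtimes Q_{U'}$, and $C_U\to Q$ is the composition of $\theta$ with $\kappa\rtimes\mathrm{Id}$. In \ref{I2}, the map $\kappa$ is the one for $R=N_U$.

\begin{definition}
For $q\in Q_{U'}$ and $\alpha\subset U'$, the \emph{shadow} of the coset $Y=qQ_\alpha$ is $\sh(Y):=\{yQ_L\mid y\in Y\}\subset\Omega$. We also count $\emptyset$ as a shadow. A shadow is \emph{small} if it is empty or equals $\sh(qQ_\alpha)$ for some $q$ and some $\alpha\neq U'$. For a small shadow $A$, let $J_A:=F(A)\cap\ker\kappa$.
\end{definition}

Every shadow other than $\Omega$ is small. Suppose $A=\sh(qQ_\alpha)$ with $\alpha\neq U'$. Then $uQ_{L\cap\alpha}\mapsto quQ_L$ is a bijection onto $A$ from the set $\Omega$ associated to the pair $(\alpha\cup\{s\},s)$. We call it a \emph{chart} for $A$. It takes shadows to shadows. Since $Q_{\alpha\cup\{s\}}$ embeds in $Q$, the chart identifies the map $\kappa$ of the smaller pair with $\kappa|_{F(A)}$, up to conjugation by $q$. In particular, $J_A$ does not depend on the compatible subgroup $R$.

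\begin{lemma}\label{lem:shadow}
Let $Y$ and $Y'$ be cosets of $Q_\alpha$ and $Q_\beta$ in $Q_{U'}$ whose shadows meet. There are $y\in Y$, $y'\in Y'$, $\lambda\subset L$, and $\gamma\subset\alpha\cap\beta$ such that $y^{-1}y'\in Q_\lambda$, the groups $C_\gamma$ and $C_\lambda$ commute, and:
\[\sh(Y)\cap\sh(Y')=\sh(yQ_\gamma)\]
\end{lemma}
\begin{proof}
Choose $y\in Y$, $y'\in Y'$, and $\lambda\subset L$ with $y^{-1}y'\in Q_\lambda$ and $|\lambda|$ as small as possible. Translate so that $y=1$. Let $\gamma$ be the set of elements of $(\alpha\cap\beta)\setminus\lambda$ that commute with all of $\lambda$. For $u\in Q_\gamma$ we have $uQ_L=uy'Q_L=y'uQ_L$, so $\sh(Q_\gamma)\subset\sh(Y)\cap\sh(Y')$.

Conversely, suppose $z\in Y$ and $z'\in Y'$ satisfy $zQ_L=z'Q_L$. By \ref{I3} for $U'$, the tuple $(y,y',z,z')$ has an exact lift. We may assume $\tilde y=1$, so that:
\[\tilde y'\in C_\lambda\qquad \tilde z\in C_\alpha\qquad \tilde z'\in\tilde y'C_\beta\qquad \tilde z^{-1}\tilde z'\in C_L\]
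Let $d$ be the shortest element of $C_\alpha\tilde y'C_\beta$. Write $\tilde y'=adb$ and $\tilde z^{-1}\tilde z'=a'db'$, with $a,a'\in C_\alpha$, with $b,b'\in C_\beta$, and with lengths adding. Then $a,d\in C_\lambda$ and $a'\in C_L$. The images of $a$ and $ad$ lie in $Y$ and $Y'$, respectively, so minimality of $\lambda$ implies that every letter of $\lambda$ occurs in $d$.

Since $\tilde za'db'=\tilde z'\in adC_\beta$, the element $u:=a^{-1}\tilde za'$ lies in $C_\alpha\cap dC_\beta d^{-1}$. Suppose $t\in\alpha\cap d\beta d^{-1}$. Distinct generators of $C$ are not conjugate, so $t\in\beta$ and $t$ commutes with $d$. Thus, every letter of $d$ is $t$ or a neighbor of $t$. The letter $t$ does not occur, since otherwise $td$ would be shorter than $d$. Hence, $t\in\gamma$, and \eqref{eq:kilmoyer} gives $u\in C_\gamma$. Now $a$ commutes with $u$, so $\tilde z=ua(a')^{-1}\in C_\gamma C_L$. Therefore, $zQ_L\in\sh(Q_\gamma)$.
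\end{proof}

\begin{corollary}\label{cor:shadow}
Intersections of shadows are shadows. If $A$ is a nonempty small shadow and $A'\subsetneq A$ is a shadow, then in any chart for $A$ the set $A'$ corresponds to a small shadow.
\end{corollary}
\begin{proof}
The first claim is immediate. For the second, assume $A'\neq\emptyset$ and apply Lemma~\ref{lem:shadow} with $Y$ the coset defining the chart. Then $A'=\sh(yQ_\gamma)$ with $yQ_\gamma\subset Y$, and $\gamma\neq\alpha$ because $A'\neq A$.
\end{proof}

\subsection{Strings}\label{sec:strings}

\begin{definition}[{cf \cite{Ott12}}]
A \emph{string of length $r$} for $(U,s)$ is a right $F(\Omega)$--set $Z$, together with subsets $Z_1,\dots,Z_r$ and small shadows $A_1,\dots,A_r$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item $Z=\bigcup_iZ_i$, and $Z_i\cap Z_j=\emptyset$ when $|i-j|\geq2$.
\item $Z_i$ is an $F(A_i)$--orbit, and each of its points has stabilizer $J_{A_i}$ in $F(A_i)$.\label{S2}
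\item $Z_i\cap Z_{i+1}$ is a single $F(A_i\cap A_{i+1})$--orbit, for $i<r$.
\item A generator $\omega\in\Omega$ fixes $z$ unless there is an $i$ with $z\in Z_i$ and $\omega\in A_i$.\label{S4}
\end{enumerate}
\end{definition}

Thus, a string consists of copies of the finite groups $K_{A_i}$, glued in a row along cosets. The definition depends only on the subgroups $N_\alpha$ with $\alpha\subsetneq U$. We first explain what \ref{I2} is good for, and then show that it can be achieved.

\begin{lemma}\label{lem:cosets}
Suppose $R=N_U$ satisfies \ref{I1} and \ref{I2}. Let $\mathcal{X}$ be the family of cosets $kK_A$, where $k\in K$ and $A$ is a shadow.
\begin{enumerate}
\item $K_A\cap K_{A'}=K_{A\cap A'}$ for all shadows $A$ and $A'$.\label{cosets:cap}
\item Pairwise intersecting members of $\mathcal{X}$ have a common point.\label{cosets:helly}
\item The intersection graph of $\mathcal{X}$ has no induced cycle of length $r$ with $4\leq r\leq n$.\label{cosets:chordal}
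\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be a small shadow. Let $F(\Omega)$ act on $K_A$ by right multiplication, via the retraction $F(\Omega)\to F(A)$ that kills the generators outside $A$. This is a string of length $1$. By \ref{I2}, the retraction descends to a retraction $p_A\colon K\to K_A$. For $A=\Omega$, let $p_A$ be the identity. We have $p_A(K_{A'})=K_{A\cap A'}$, which gives \eqref{cosets:cap}.

Suppose $X_1,X_2,X_3\in\mathcal{X}$ pairwise intersect, and choose $x_{ij}\in X_i\cap X_j$. Translate so that $X_1=K_A$. If $X_2$ is a coset of $K_{A'}$, then $x_{23}\in x_{12}K_{A'}$, so $p_A(x_{23})\in x_{12}K_{A\cap A'}\subset X_1\cap X_2$. Similarly, $p_A(x_{23})\in X_3$. This proves \eqref{cosets:helly} for three cosets. By \eqref{cosets:cap}, $\mathcal{X}$ is closed under nonempty intersections, so the general case follows by induction.

Suppose $X_1,\dots,X_r$ is an induced cycle with $4\leq r\leq n$, where $X_i$ is a coset of $K_{A_i}$. No $X_i$ is all of $K$, so the $A_i$ are small. Take disjoint copies $Z_i$ of the $X_i$. For $i<r$, glue $Z_i$ to $Z_{i+1}$ along $X_i\cap X_{i+1}$, but do not glue $Z_r$ to $Z_1$. Let $\omega\in\Omega$ act by right multiplication by $\kappa(\omega)$ on every $Z_i$ with $\omega\in A_i$, and trivially on the remaining points. Since $X_{i-1}\cap X_{i+1}=\emptyset$, and by \eqref{cosets:cap}, this defines a string.

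Choose $x_i\in X_i\cap X_{i+1}$ for $1\leq i<r$, and choose $x_0=x_r\in X_r\cap X_1$. Choose $f_i\in F(A_i)$ with $\kappa(f_i)=x_{i-1}^{-1}x_i$. Then $f_1\cdots f_r$ lies in $\ker\kappa$, and it moves the copy of $x_0$ in $Z_1$ to the copy in $Z_r$. These are different points, contradicting \ref{I2}.
\end{proof}

The next lemma says that imposing \ref{I2} does not disturb the quotients of lower rank.

\begin{lemma}\label{lem:heredity}
For every small shadow $A$, the group $J_A$ acts trivially on every string $Z$ of length at most $n$.
\end{lemma}
\begin{proof}
Assume $A\neq\emptyset$. By a \emph{piece of index $i$} we mean an $F(A\cap A_i)$--orbit in $Z_i$. Use \ref{S2} to identify $Z_i$ with $K_{A_i}$. Then a piece of index $i$ is a coset of $K_{A\cap A_i}$, and $Z_i\cap Z_{i\pm1}$ is a coset of $K_{A_i\cap A_{i\pm1}}$. If $A_i\neq\emptyset$, then Corollary~\ref{cor:shadow} lets us apply Lemma~\ref{lem:cosets}~\eqref{cosets:cap} in a chart for $A_i$, where it holds by induction. If $A_i=\emptyset$, then $Z_i$ is a point. In either case, a piece of index $i$ meets $Z_{i\pm1}$ in at most one $F(A\cap A_i\cap A_{i\pm1})$--orbit. Thus, it meets at most one piece of index $i+1$ and at most one of index $i-1$.

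Consider a maximal sequence $P_a,\dots,P_b$ of pieces, where $P_i$ has index $i$ and meets $P_{i+1}$. By \ref{S4}, their union $O$ is $F(A)$--invariant. Every point of $Z$ lies in such a union, so it suffices to show that $J_A$ acts trivially on $O$.

If $A\subset A_i$ for some $a\leq i\leq b$, then $O$ is the single $F(A)$--orbit $P_i$, and $J_A\leq J_{A_i}$ acts trivially on it. Otherwise, choose a chart for $A$, coming from a pair $(\alpha\cup\{s\},s)$. By Corollary~\ref{cor:shadow}, each $A\cap A_i$ with $a\leq i\leq b$ is a small shadow in this chart. Hence, $O$, with the subsets $P_i$ and the shadows $A\cap A_i$, is a string of length at most $n$ for $(\alpha\cup\{s\},s)$. Since $\alpha\cup\{s\}\subsetneq U$, condition \ref{I2} for that set says that $J_A$ acts trivially on $O$.
\end{proof}

We can now define $N_U$. Let $J^s\leq F(\Omega)$ consist of the elements that act trivially on all strings of length at most $n$ for $(U,s)$. These strings have bounded cardinality, so $J^s$ has finite index. The group $Q_{U'}$ permutes the small shadows and the subgroups $J_A$, so $J^s$ is normal in $F(\Omega)\rtimes Q_{U'}$. Writing $\theta_s$ for the map $\theta$ associated to $s$, set:
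\begin{equation}\label{eq:NU}
N_U:=R_U\cap\bigcap_{s\in U}\theta_s^{-1}(J^s)
\end{equation}

\begin{lemma}\label{lem:I1I2}
$N_U$ satisfies \ref{I1} and \ref{I2}.
\end{lemma}
\begin{proof}
For \ref{I1}, we must show that $\theta_s(N_\alpha)\leq J^s$ for $\alpha\subsetneq U$ and $s\in U$. If $s\notin\alpha$, then $\theta_s(N_\alpha)$ is trivial. If $s\in\alpha$, then $A:=\sh(Q_{\alpha\setminus\{s\}})$ is small and $\theta_s(C_\alpha)\leq F(A)\rtimes Q_{\alpha\setminus\{s\}}$. Since $N_\alpha$ dies in $C_U/R_U$, we have $\theta_s(N_\alpha)\leq J_A$. Lemma~\ref{lem:heredity} gives $J_A\leq J^s$.

In particular, $N_U$ is compatible. For $R=N_U$, every element of $\ker\kappa$ has the form $\theta_s(w)$ with $w\in N_U$, so it lies in $J^s$. This is \ref{I2}.
\end{proof}

\subsection{Trees of cosets}

A finite graph is \emph{chordal} if it has no induced cycle of length at least $4$. A connected chordal graph has at most as many maximal cliques as vertices, and it has a \emph{clique tree} \cite{Gav74}. This is a tree whose nodes are the maximal cliques, in which adjacent nodes intersect, and in which the nodes containing any given vertex span a subtree.

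\begin{proposition}\label{prop:I3}
$N_U$ satisfies \ref{I3}.
\end{proposition}
\begin{proof}
Let $\mu:=m_{|U|}$ and $x_1,\dots,x_\mu\in Q_U$. Fix any $s\in U$, and write $x_i=k_iq_i$ with $k_i\in K$ and $q_i\in Q_{U'}$. Let $U_{ij}\subset U$ be the smallest subset with $x_i^{-1}x_j\in Q_{U_{ij}}$. We need lifts with $\tilde x_i^{-1}\tilde x_j\in C_{U_{ij}}$.

Put $\alpha_{ij}:=U_{ij}\setminus\{s\}$ and $Y_{ij}:=q_iQ_{\alpha_{ij}}$. Put $A_{ij}:=\sh(Y_{ij})$ if $s\in U_{ij}$, and $A_{ij}:=\emptyset$ otherwise. We have:
\begin{equation}\label{eq:split}
x_i^{-1}x_j=(q_i^{-1}k_i^{-1}k_jq_i)(q_i^{-1}q_j)
\end{equation}
Retracting to $Q_{U'}$ shows that $q_j\in Y_{ij}$. It follows that $k_i^{-1}k_j\in q_i(K\cap Q_{U_{ij}})q_i^{-1}=K_{A_{ij}}$. Thus, the coset $X_{ij}:=k_iK_{A_{ij}}$ contains both $k_i$ and $k_j$. Note that $X_{ii}=\{k_i\}$.

\emph{Step 1: Arrange the $k_i$ along a tree.} Consider the graph whose vertices are the $\mu^2$ pairs $(i,j)$, with two pairs adjacent when their cosets $X_{ij}$ meet. It is connected. Since $\mu^2\leq n$, it is chordal, by Lemma~\ref{lem:cosets}~\eqref{cosets:chordal}. Let $\mathcal{T}$ be a clique tree. For each node $\tau$, Lemma~\ref{lem:cosets}~\eqref{cosets:helly} provides $z_\tau\in\bigcap_{(i,j)\in\tau}X_{ij}$.

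The pairs whose cosets contain $k_i$ form a maximal clique $\tau_i$, and $z_{\tau_i}=k_i$. Both $\tau_i$ and $\tau_j$ contain $(i,j)$, so every node between them does too.

For an edge $e$ of $\mathcal{T}$ from $\tau$ to $\tau'$, let $I_e:=\tau\cap\tau'$ and $A_e:=\bigcap_{(i,j)\in I_e}A_{ij}$. By Lemma~\ref{lem:cosets}~\eqref{cosets:cap}, we have $z_\tau^{-1}z_{\tau'}\in K_{A_e}$.

\emph{Step 2: Lift the $q_i$, together with witnesses for the intersections $A_e$.} Let $e$ be an edge with $A_e\neq\emptyset$, so that $s\in U_{ij}$ for all $(i,j)\in I_e$. List the cosets $Y_{ij}$ with $(i,j)\in I_e$ as $Y_1,\dots,Y_c$. Write $P_1:=Y_1=y_1Q_{\gamma_1}$, and put $y_1':=y_1$ and $\lambda_1:=\emptyset$. For $l>1$, apply Lemma~\ref{lem:shadow} to $P_{l-1}$ and $Y_l$. This gives $y_l\in P_{l-1}$, $y_l'\in Y_l$, $\lambda_l$, and $\gamma_l$, and we put $P_l:=y_lQ_{\gamma_l}$. Then $\sh(P_c)=A_e$.

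The $q_i$, together with the $y_l$ and $y'_l$ for all such edges, form a tuple in $Q_{U'}$ of length at most $\mu+2\mu^4\leq m_{|U'|}$. Take an exact lift of this tuple to $C_{U'}$. Put $\tilde Y_{ij}:=\tilde q_iC_{\alpha_{ij}}$ and $\tilde P_l:=\tilde y_lC_{\gamma_l}$. Exactness gives:
\[\tilde q_j\in\tilde Y_{ij}\qquad \tilde P_l\subset\tilde P_{l-1}\qquad \tilde y_l'\in\tilde Y_l\qquad b_l:=\tilde y_l^{-1}\tilde y_l'\in C_{\lambda_l}\]

\emph{Step 3: Lift the edges of the tree.} For each edge $e$, define:
\[D_e:=\bigcap_{(i,j)\in I_e}\tilde q_iC_{U_{ij}}\tilde q_i^{-1}\]
We claim that the image of $D_e$ in $Q_U$ contains $K_{A_e}$. Assume $A_e\neq\emptyset$, and let $g\in\tilde P_c$. For each $l$, write $g=\tilde y_lu$ with $u\in C_{\gamma_l}$. The element $b_l$ commutes with both $u$ and $s$. Thus, $gb_l=\tilde y_l'u\in\tilde Y_l$ and $gsg^{-1}=(gb_l)s(gb_l)^{-1}$. This holds for every $l$, so $gsg^{-1}\in D_e$. As $g$ ranges over $\tilde P_c$, the images of these reflections generate $K_{\sh(P_c)}=K_{A_e}$, which proves the claim.

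Since $\mathcal{T}$ is a tree, we can now choose lifts $\tilde z_\tau\in C_U$ one node at a time, so that $\tilde z_\tau^{-1}\tilde z_{\tau'}\in D_e$ for every edge $e$ from $\tau$ to $\tau'$. Put $\tilde k_i:=\tilde z_{\tau_i}$ and $\tilde x_i:=\tilde k_i\tilde q_i$. Every edge $e$ between $\tau_i$ and $\tau_j$ has $(i,j)\in I_e$, so $\tilde k_i^{-1}\tilde k_j\in\tilde q_iC_{U_{ij}}\tilde q_i^{-1}$. Factoring as in \eqref{eq:split} gives $\tilde x_i^{-1}\tilde x_j\in C_{U_{ij}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Lemma~\ref{lem:I1I2} and Proposition~\ref{prop:I3} complete the induction. Take $N:=N_V$. Definition \eqref{eq:NU} involves no choices, so an automorphism $\xi$ of $\Gamma$ takes $N_U$ to $N_{\xi(U)}$. In particular, it preserves $N$.
\end{proof}

\section{Filling the coned-off graph}\label{sec:filling}

Let $\cF$ be an admissible family for $(C,V)$, and let $X:=X_\cF$. For a finite index normal subgroup $N$ of $C$, define the \emph{filling}:
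\[G_N:=C/\ncl{N\cap C_U\mid U\in\cF}\]
The map $C\to C/N$ factors through $G_N$. For $U\in\cF$, the image of $C_U$ in $G_N$ is the finite group $C_U/(N\cap C_U)$, and this group injects into $C/N$.

\begin{theorem}[Filling]\label{thm:filling}
Let $H_1,\dots,H_r\leq C$ be finitely generated subgroups whose orbit maps to $X$ are quasiisometric embeddings. There exists $m$ with the following property. If $N$ is a torsion-free, finite index, normal subgroup such that $C\to C/N$ lifts $m$--tuples, then $G_N$ is hyperbolic and each $H_i$ embeds in $G_N$ as a quasiconvex subgroup.
\end{theorem}

Let $X_N$ be the Cayley graph of $G_N$ with respect to the nontrivial elements of the images of the $C_U$, for $U\in\cF$. This is a finite generating set. The map $X\to X_N$ is $1$--Lipschitz on vertices. The theorem will follow from the fact that this map has local sections.

\begin{lemma}\label{lem:section}
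Suppose $N$ is torsion-free and $C\to C/N$ lifts $m$--tuples. Every connected subgraph of $X_N$ with at most $m$ vertices lifts to $X$, in such a way that an edge labelled by the image of $s\in V$ lifts to an edge labelled $s$.
\end{lemma}
\begin{proof}
Let $g_i$ be the vertices, and let $\tilde x_i$ be an exact lift of their images in $C/N$. After left multiplication by an element of $N$, we may assume that $\tilde x_1$ maps to $g_1$. Suppose $g_i$ and $g_j$ are adjacent, with $g_i^{-1}g_j$ in the image of $C_U$ for some $U\in\cF$. By exactness, $\tilde x_i^{-1}\tilde x_j\in C_U$. The image of $C_U$ in $G_N$ injects into $C/N$, so $\tilde x_i^{-1}\tilde x_j$ maps to $g_i^{-1}g_j$. By connectedness, $\tilde x_i$ maps to $g_i$ for all $i$. For the last assertion, take $U=\{s\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
By Lemma~\ref{lem:XF}, there is an integer $\delta>2$ such that $X$ is $(\delta-2)$--hyperbolic. Let $\sigma:=10^8\delta$, and suppose $m\geq6(2\sigma+2)$.

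Given four points in a ball of radius $\sigma$ in $X_N$, choose a nearest vertex to each, and join these vertices by six geodesics. By Lemma~\ref{lem:section}, the union of the geodesics lifts to $X$. The lifted paths are geodesics, since $X\to X_N$ does not increase distances. Thus, the four vertices satisfy the four-point condition with constant $\delta-2$, and the original points satisfy it with constant $\delta$.

The group $G_N$ is presented by the multiplication tables of the images of the $C_U$, together with the Coxeter relations. Hence, $\pi_1(X_N)$ is normally generated by loops of length at most $4$. By Theorem~\ref{thm:CH}, $X_N$ is $300\delta$--hyperbolic. So $G_N$ is a hyperbolic group, and the hyperbolicity constant of $X_N$ does not depend on $N$.

Next, let $w\in C$ have word length at most $m/2$ with respect to $V$, and let $\bar w$ be its image in $G_N$. Form a loop in $X_N$ from the path spelled by a reduced word for $w$ and a geodesic from $\bar w$ to $1$. By Lemma~\ref{lem:section}, this loop lifts to a loop based at $1$, and the first path lifts to one ending at $w$. Therefore:
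\begin{equation}\label{eq:local}
d_{X_N}(1,\bar w)=d_X(1,w)
\end{equation}

Geodesics of $H_i$ map to uniform quasigeodesics in $X$. By \eqref{eq:local}, they map to local quasigeodesics in $X_N$, with the same constants, at a scale that tends to infinity with $m$. In a hyperbolic space, local quasigeodesics at a sufficiently large scale are uniform quasigeodesics. The required scale depends only on the quasigeodesic and hyperbolicity constants \cite[Chapter~3, Theorem~1.4]{CDP90}. Thus, for large $m$, each map $H_i\to G_N$ is a quasiisometric embedding. Its image is quasiconvex. Its kernel is a finite subgroup of $N$, so it is trivial.
\end{proof}

Combining Theorem~\ref{thm:lifting}, Theorem~\ref{thm:filling} for $\cF=\cF_0$, and Theorem~\ref{thm:CCT}~\eqref{CCT:hyp} gives:

\begin{corollary}\label{cor:filling}
Let $H_1,\dots,H_r$ be stable subgroups of $C$. Every finite index subgroup of $C$ contains an $\Aut(\Gamma)$--invariant, finite index, normal subgroup $N$ of $C$ such that $C/\ncl{N\cap C_U\mid U\text{ wide}}$ is hyperbolic and each $H_i$ embeds in it as a quasiconvex subgroup.
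\end{corollary}

\section{Hyperbolic quotients}\label{sec:quotients}

Throughout this section, $(W,S)$ is irreducible of finite rank and is neither spherical nor affine. In particular, $|S|\geq3$.

\begin{theorem}\label{thm:main}
For every finite $B\subset W$ there is an epimorphism from $W$ to a non-elementary hyperbolic group without nontrivial finite normal subgroups that is injective on $B$ and takes every proper parabolic subgroup to a finite group.
\end{theorem}

Section~\ref{sec:color} maps $W$ to a finite extension of a right-angled Coxeter group $C$. Section~\ref{sec:nesting} shows that every nontrivial normal subgroup of $W$ contains an element that remains loxodromic after all proper parabolic subgroups of $C$ are coned off. Section~\ref{sec:proof} applies the filling theorem.

\subsection{Coloring the walls}\label{sec:color}

The construction in this subsection is due to Haglund and Wise \cite{HW10}. We include proofs to obtain the exact statements we need. Given a finite index normal subgroup $W'$ of $W$, the \emph{color} of a wall is its $W'$--orbit.

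\begin{lemma}\label{lem:color}
We can choose $W'$ so that:
\begin{enumerate}
\item Transverse walls have distinct colors.\label{color:transverse}
\item If $M$ and $M'$ osculate, then they have distinct colors, and no wall with the color of $M$ is transverse to a wall with the color of $M'$.\label{color:osculate}
\item For $s\in S$, no wall meeting $\Sigma_{S\setminus\{s\}}$ has the color of the wall fixed by $s$.\label{color:parabolic}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal{O}$ be the ring generated by the algebraic integers $2\cos(\pi/m_{st})$, where $m_{st}$ is the order of $st$. The Tits representation preserves the module $\Lambda:=\bigoplus_{s\in S}\mathcal{O}e_s$ and the form $\langle e_s,e_t\rangle:=-2\cos(\pi/m_{st})$. Each wall corresponds equivariantly to a pair of roots $\pm e\in\Lambda$, with $\langle e,e\rangle=2$. Walls with roots $e$ and $e'$ are transverse if and only if $|\langle e,e'\rangle|<2$.

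Both $\mathcal{O}$ and $\Lambda$ are free Abelian groups of finite rank. There are finitely many orbits of pairs of walls that are equal, transverse, or osculating. Thus, we can choose a prime $p$ with two properties. First, the finitely many values $\langle e,e'\rangle$ for such pairs remain distinct modulo $p\mathcal{O}$. Second, $e-e'\notin p\Lambda$ whenever $e$ and $e'$ are roots of osculating walls.

Let $W'$ be the kernel of the action on $\Lambda/p\Lambda$. Walls of the same color have congruent roots, up to sign. This gives \eqref{color:transverse} and \eqref{color:osculate}. For \eqref{color:parabolic}, the roots of a wall meeting $\Sigma_{S\setminus\{s\}}$ have $e_s$--coordinate $0$, so they are not congruent to $\pm e_s$.
\end{proof}

Fix such a $W'$, and let $V$ be the finite set of colors. Let $\Gamma$ be the graph on $V$ in which two colors are adjacent if they have transverse representatives, and let $C$ be its right-angled Coxeter group. The action of $W$ on walls induces a homomorphism $W\to\Aut(\Gamma):w\mapsto\xi_w$ that is trivial on $W'$.

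The \emph{label} of an edge path in $\Sigma$ is the sequence of colors of the walls that it crosses. The boundary of a $2$--cell has label $v_1\cdots v_kv_1\cdots v_k$, where the $v_i$ are pairwise adjacent in $\Gamma$. This word is trivial in $C$. Since $\Sigma$ is simply connected, the label of a path from $1$ to $w$ represents an element $\Phi(w)\in C$ that depends only on $w$. We have $\Phi(ww')=\Phi(w)\,\xi_w(\Phi(w'))$, so we get a homomorphism:
\[\phi\colon W\to C\rtimes\Aut(\Gamma):w\mapsto(\Phi(w),\xi_w)\]
On $W'$ it agrees with $\Phi$. By Lemma~\ref{lem:color}~\eqref{color:parabolic}, for each $s\in S$ there is a color $v$ such that:
\begin{equation}\label{eq:parabolic}
\phi(W'\cap W_{S\setminus\{s\}})\leq C_{V\setminus\{v\}}
\end{equation}

\begin{lemma}\label{lem:reduced}
The label of a geodesic in $\Sigma^{(1)}$ is a reduced word in $C$.
\end{lemma}
\begin{proof}
If not, then the geodesic crosses a wall $M$ and later a wall $M''$ of the same color $v$, and all walls crossed in between have colors adjacent to $v$. The walls $M$ and $M''$ are distinct, so they are disjoint, by Lemma~\ref{lem:color}~\eqref{color:transverse}. Some wall $M'$ that osculates $M$ either equals $M''$ or separates $M$ from $M''$. The geodesic crosses $M'$ after $M$ and no later than $M''$. Hence, the color of $M'$ is equal or adjacent to $v$, contradicting Lemma~\ref{lem:color}~\eqref{color:osculate}.
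\end{proof}

\subsection{Nesting halfspaces}\label{sec:nesting}

\begin{lemma}\label{lem:dense}
Every halfspace of $\Sigma$ contains a wall of every color.
\end{lemma}
\begin{proof}
Let $M$ be a wall. Its orbit is infinite, so $wM\neq M$ for some $w\in W'$. The walls $M$ and $wM$ are disjoint, by Lemma~\ref{lem:color}~\eqref{color:transverse}. The element $t:=r_{wM}r_M=w(r_Mw^{-1}r_M)$ lies in $W'$. Thus, $(t^jM)_{j\in\mathbb{Z}}$ is a biinfinite chain of walls with the color of $M$. The number of walls meeting a ball is bounded in terms of its radius, so it also follows that every halfspace contains arbitrarily large balls.

Take $\ell$, $M_1$, and $M_2$ from Theorem~\ref{thm:CCT}~\eqref{CCT:fine}. Let $\fh_2\subset\fh_1$ be nested halfspaces with $\partial\fh_i=M_i$. Given a color, choose a chain of $2\ell$ walls of that color and a ball meeting all of them. Since $W'$ acts cocompactly, after translating by $W'$ we may assume that the ball lies in $\fh_2$. Any wall of the chain that is not contained in $\fh_1$ meets both $\fh_2$ and the complement of $\fh_1$, so it is transverse to both $M_1$ and $M_2$. This cannot happen for all $2\ell$ walls. Hence, $\fh_1$ contains a wall of every color. Since $W$ permutes the colors, so does every $W$--translate of $\fh_1$.

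Now let $\fh$ be any halfspace. We have shown that $\fh_1$ contains a translate of $\partial\fh$. One of the two halfspaces of that wall contains $\fh_1^*=r_{M_1}\fh_1$, and both of them are $W$--translates of $\fh$. Therefore, $\fh$ contains a $W$--translate of $\fh_1$.
\end{proof}

If $\fh$ contains a wall, then it strictly contains one of the halfspaces of that wall. Hence, Lemma~\ref{lem:dense} also shows that every halfspace contains a $W$--translate of every other.

\begin{lemma}\label{lem:contract}
Let $D\leq W'$ be a nontrivial normal subgroup of $W$. For all halfspaces $\fk\subset\fh$ there is $g\in D$ with $g\fh\subset\fk$.
\end{lemma}
\begin{proof}
A nontrivial $w\in D$ is not central, so it moves some wall $M$. Then $M':=wM$ is disjoint from $M$, and $t:=r_{M'}r_M$ lies in $D$. Let $\mathfrak{a}$ and $\mathfrak{a}'$ be the disjoint halfspaces bounded by $M$ and $M'$. By Theorem~\ref{thm:CR}, there is a halfspace $\mathfrak{c}$ disjoint from both. We have $r_M\mathfrak{c}\subset\mathfrak{a}$ and $r_{M'}\mathfrak{a}\subset\mathfrak{a}'$, so $t\mathfrak{c}\subset\mathfrak{c}^*$.

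Choose $u\in W$ with $u\mathfrak{c}^*\subset\fk$. Then $\fk^*\subset u\mathfrak{c}$, so $g_1:=utu^{-1}\in D$ satisfies $g_1\fk^*\subset\fk$. The same argument, applied to $\fh^*$ in place of $\fk$, gives $g_2\in D$ with $g_2\fh\subset\fh^*\subset\fk^*$. Take $g:=g_1g_2$.
\end{proof}

\begin{proposition}\label{prop:loxodromic}
The family $\cF$ of all proper subsets of $V$ is admissible for $(C,V)$. Every nontrivial normal subgroup $D$ of $W$ contains an element $g\in W'$ such that $\phi(g)$ acts loxodromically on $X_\cF$.
\end{proposition}
\begin{proof}
The group $D$ is infinite, so after replacing it by $D\cap W'$ we may assume $D\leq W'$. By Lemma~\ref{lem:dense}, there is a strictly descending sequence of halfspaces, from some $\fh_0$ to some $\fk\subsetneq\fh_0$, whose walls exhibit every color. By Lemma~\ref{lem:contract}, there is $g\in D$ with $g\fh_0\subset\fk$. Extend and refine the sequence to
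\[\fh_0\supsetneq\fh_1\supsetneq\dots\supsetneq\fh_c=g\fh_0\]
so that consecutive walls osculate. Continue it periodically by $\fh_{i+c}:=g\fh_i$, and let $v_i$ be the color of $\partial\fh_i$. The sequence $(v_i)$ has period $c$ and contains every color. By Lemma~\ref{lem:color}~\eqref{color:osculate}, $v_i$ and $v_{i+1}$ are distinct and nonadjacent. Thus, $(C,V)$ is irreducible of rank at least $2$. An irreducible right-angled system is never affine of rank at least $3$, so $V$ is not wide, and $\cF$ is admissible.

Choose a vertex $x\in g^{-1}\fh_0\setminus\fh_0$. For $j\geq1$, a geodesic in $\Sigma^{(1)}$ from $x$ to $g^{j+1}x$ crosses $\partial\fh_0,\dots,\partial\fh_{jc}$, in that order. By Lemma~\ref{lem:reduced}, its label spells a geodesic in the Cayley graph of $(C,V)$ from $\Phi(x)$ to $\phi(g)^{j+1}\Phi(x)$. Let $M_0',\dots,M'_{jc}$ be the walls of the Davis complex of $C$ dual to the corresponding edges. Every edge dual to $M_i'$ is labelled $v_i$, and transverse walls have commuting labels. Hence, consecutive walls $M_i'$ are disjoint. Since they are crossed in order by a geodesic, they form a chain.

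The endpoints of an edge of $X_\cF$ are joined by a word that omits some letter of $V$. The walls of the chain that separate these endpoints are consecutive, and any $c$ consecutive walls exhibit every letter. So there are fewer than $c$ of them. All $jc+1$ walls of the chain separate $\Phi(x)$ from $\phi(g)^{j+1}\Phi(x)$, so the distance between these two points in $X_\cF$ is greater than $j$.
\end{proof}

\subsection{The quotient theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $|B|\geq2$. Let $\cF$ be the family of proper subsets of $V$. For each nontrivial $w\in B^{-1}B$, Proposition~\ref{prop:loxodromic} gives $g_w\in W'$ in the normal closure of $w$ such that $\phi(g_w)$ is loxodromic on $X_\cF$. Take $m$ from Theorem~\ref{thm:filling} for the cyclic groups $\langle\phi(g_w)\rangle$, and take $N$ from Theorem~\ref{thm:lifting}.

Both $N$ and $\cF$ are $\Aut(\Gamma)$--invariant, so $\Aut(\Gamma)$ acts on $G_N$. The group $G_0:=G_N\rtimes\Aut(\Gamma)$ is hyperbolic, and $\phi$ induces a homomorphism $\psi\colon W\to G_0$. Every $\psi(g_w)$ has infinite order. By \eqref{eq:parabolic}, every proper parabolic subgroup of $W$ has finite image.

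We claim that the infinite group $H:=\psi(W)$ is non-elementary. Otherwise it is virtually cyclic, so it acts isometrically on $\mathbb{R}$ without a global fixed point. Since $|S|\geq3$, any two elements of $S$ generate a subgroup with finite image, so they have a common fixed point. The fixed set of each generator is a point or the whole line, so all the generators have a common fixed point. This is a contradiction.

Let $E:=E_{G_0}(H)$, and let $G_1$ be the normalizer of $E$ in $G_0$. It contains the centralizer of $E$ with finite index. Centralizers of finite sets are quasiconvex \cite[Chapter~III.$\Gamma$]{BH99}, so $G_1$ is hyperbolic, and so is $G_2:=G_1/E$. The image $H_2$ of $H$ in $G_2$ is non-elementary, and $E_{G_2}(H_2)$ is trivial, by maximality of $E$.

The map $W\to G_2$ is injective on $B$. Indeed, if $\psi(w)\in E$ for some nontrivial $w\in B^{-1}B$, then $\psi(g_w)\in E$, because $H$ normalizes $E$. This is impossible, since $E$ is finite.

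Finally, apply Theorem~\ref{thm:Ols} to $H_2\leq G_2$ and the image of $B$. This gives a non-elementary hyperbolic quotient $G$ of $G_2$, without nontrivial finite normal subgroups, such that $W\to G$ is surjective and is injective on $B$. Proper parabolic subgroups still have finite image.
\end{proof}

\begin{corollary}\label{cor:main}
A finite rank Coxeter group has a non-elementary hyperbolic quotient if and only if it is not virtually Abelian. In that case it has such a quotient with property (T), and so does the corresponding Artin group.
\end{corollary}
\begin{proof}
Quotients of virtually Abelian groups are virtually Abelian, so they are not non-elementary hyperbolic. A Coxeter group that is not virtually Abelian surjects onto an irreducible factor that is neither spherical nor affine. Hence, it surjects onto a group $G$ as in Theorem~\ref{thm:main}.

Let $P$ be an infinite torsion-free hyperbolic group with property (T), such as a torsion-free uniform lattice in $\mathrm{Sp}(2,1)$. Neither factor of the hyperbolic group $G*P$ normalizes a nontrivial finite subgroup. By Theorem~\ref{thm:Ols}, $G$ and $P$ have a common non-elementary hyperbolic quotient, and it inherits property (T) from $P$. The last assertion holds because an Artin group surjects onto its Coxeter group.
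\end{proof}

\end{document}
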